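\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cl}{\operatorname{cl}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The local reflection principle]{The local reflection principle for real-analytic hypersurfaces of finite type in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded holomorphic map into $\C^n$, defined on one side of a real-analytic hypersurface of finite type in $\C^n$, extends holomorphically across it if its cluster values lie in another such hypersurface. It is enough to check this condition near a single cluster value. No continuity, properness or pseudoconvexity is assumed. In particular, a proper holomorphic map between arbitrary bounded domains of $\C^n$ extends past a boundary point $p$ as soon as the boundaries are real-analytic of finite type near $p$ and near one point of the cluster set of $p$.
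\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In one variable, the Schwarz reflection principle says that a holomorphic function on one side of a real-analytic arc extends across it if its cluster values lie on another real-analytic arc. The statement is local, the function need not be proper or finitely valent, and continuity up to the arc is part of the conclusion.

In several variables, complex curves in the hypersurfaces are an obstruction, so one works with hypersurfaces of finite type. For maps which are known to be continuous, the problem was solved by Diederich and Pinchuk \cite{DP03}. Without this assumption, most results concern proper maps between bounded domains whose whole boundaries are real-analytic. For such maps, holomorphic extension has been proved:
\begin{enumerate}
\item for pseudoconvex domains, in \cite{BR, DF88},
\item in $\C^2$, in \cite{DP95},
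\item when the target has real-algebraic boundary, in \cite{Sh},
\item in general, very recently, by Edigarian \cite{E}, as conjectured in \cite{DP98}.
\end{enumerate}
The argument in \cite{E} uses the finite degree of the map. It also uses the regularity of the whole boundary, since it is an iteration in which each step may move the base point by a definite distance.

Much less is known under local hypotheses. The local continuity theorems of \cite{FR, BS} require some form of convexity, such as plurisubharmonic barriers. In $\C^2$, Shafikov and Verma \cite{SV03} proved extension for proper maps between bounded domains when the cluster set of a real-analytic boundary piece $M$ of finite type lies in another such piece $M'$. In \cite{SV12}, again in $\C^2$, they replaced properness by a condition on cluster sets, at a point $p\in M$ which is either strongly pseudoconvex, or such that $M$ is pseudoconvex near $p$ and the cluster set of $p$ is bounded and contained in $M'$. To our knowledge, for $n\geq 3$ the local problem was open even for biholomorphisms, and for non-proper maps it was open in general already for $n=2$.

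In this paper we solve the local problem for bounded maps in every dimension $n\geq 2$. We first fix the terminology.

If $\Omega\subset\C^n$ is a domain, $f:\Omega\to\C^n$ is a map and $E\subset\partial\Omega$, the {\sl cluster set} $\cl_f(E)$ is the set of limits of sequences $f(z_k)$, where $z_k\in\Omega$ converges to a point of $E$.

\begin{definition}
Let $U\subset\C^n$ be open.
\begin{itemize}
\item A {\sl real-analytic hypersurface of finite type in $U$} is a closed real-analytic submanifold of $U$ of real codimension one which contains no non-constant germ of a holomorphic curve.
\item A domain $\Omega$ is {\sl real-analytic of finite type at $p\in\partial\Omega$} if, for some neighborhood $U$ of $p$, we have $\Omega\cap U=\{\rho<0\}$, where $\rho$ is real-analytic on $U$, $d\rho\neq0$, and $\{\rho=0\}$ is of finite type.
\end{itemize}
\end{definition}

Our main result reads as follows.

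\begin{theorem}\label{thm-main}
Let $\Omega\subset\C^n$ be a domain which is real-analytic of finite type at $p\in\partial\Omega$. Let $f:\Omega\to\C^n$ be holomorphic and bounded near $p$, and let $q\in\cl_f(p)$. Assume that there are open neighborhoods $U$ of $p$ and $V$ of $q$, and a real-analytic hypersurface of finite type $M'$ in $V$, such that
\begin{equation}\label{eq-cluster}
\cl_f(\partial\Omega\cap U)\cap V\subset M'.
\end{equation}
Then $f$ extends holomorphically to a neighborhood of $p$.
\end{theorem}

Nothing is required of the cluster values outside $V$. The map may have infinite valence, and it need not take its values on one side of $M'$. The counterpart of the Schwarz principle is a special case:

\begin{corollary}\label{cor-schwarz}
Let $\Omega\subset\C^n$ be real-analytic of finite type at every point of a relatively open set $M\subset\partial\Omega$, and let $M'$ be a real-analytic hypersurface of finite type in an open subset of $\C^n$. Every bounded holomorphic map $f:\Omega\to\C^n$ with $\cl_f(M)\subset M'$ extends holomorphically across every point of $M$.
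\end{corollary}

For maps between domains, one pair of regular boundary points suffices:

\begin{corollary}\label{cor-proper}
Let $D,D'\subset\C^n$ be domains, with $D'$ bounded, and let $f:D\to D'$ be holomorphic. Let $p\in\partial D$ and $q\in\cl_f(p)$. Assume that $f$ is proper or, more generally, that $\cl_f(\partial D\cap U)\cap D'=\emptyset$ for some neighborhood $U$ of $p$. If $D$ and $D'$ are real-analytic of finite type at $p$ and $q$ respectively, then $f$ extends holomorphically to a neighborhood of $p$.
\end{corollary}

Compact real-analytic hypersurfaces of $\C^n$ are of finite type \cite{DF78}, so Corollary~\ref{cor-proper} contains (1)--(4). It also contains the extension theorem of \cite{SV03}, and Theorem~\ref{thm-main} contains that of \cite{SV12} for maps bounded near $p$. (At a strongly pseudoconvex point, \cite{SV12} does not assume boundedness.)

In view of \cite{DP03}, what has to be proved is continuity.

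\begin{theorem}\label{thm-holder}
Under the hypotheses of Theorem~\ref{thm-main}, there is a neighborhood $W$ of $p$ such that $f$ is H\"older continuous on $\Omega\cap W$.
\end{theorem}

As in \cite{DF79, E}, we derive continuity from a bound on the distance from $f(z)$ to $M'$. Such bounds are usually obtained through the inverse correspondence, which is not available here. Nor can one localize with plurisubharmonic peak functions, because they need not exist (Example~\ref{ex-peak}). We apply instead the maximum principle along the leaves of $n$ holomorphic foliations by curves, built from $f$. By finite type, a leaf which stays close to $\partial\Omega$ is a graph only over very small discs. A convex function of the logarithm of the radius of these discs then has a large Laplacian along the leaf, and this takes the place of a peak function.

Section~\ref{S2} collects the tools, and the results stated above are proved in Section~\ref{S3}. Section~\ref{S4} contains examples on the role of the hypotheses.

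\section{Preliminary results}\label{S2}

We write $B(x,t)$ for the Euclidean ball in $\C^n$, $B_t=B(0,t)$, $\Delta_t=\{\zeta\in\C:|\zeta|<t\}$ and $\Delta=\Delta_1$. The letters $c,C$ denote positive constants which may change from line to line.

We shall use the following result \cite[Theorem~1.1]{DP03}.

\begin{theorem}[Diederich--Pinchuk]\label{thm-DP}
Let $M,M'$ be real-analytic hypersurfaces of finite type in open subsets of $\C^n$. Every continuous CR map $M\to M'$ extends holomorphically to a neighborhood of $M$.
\end{theorem}

Apart from this theorem, finite type enters only through the next lemma. It is a variant of \cite[Lemma~4.1]{E}, where $\rho\circ\varphi$ is assumed small on the whole disc, and the first half of the proof follows the one given there.

\begin{lemma}\label{lem-disc}
Let $\{\rho=0\}$ be a real-analytic hypersurface of finite type in a neighborhood of a closed ball $\overline B$, with real-analytic defining function $\rho$. There exist $C>0$ and $\alpha\in(0,1]$ with the following property. If $\varphi:\Delta\to\overline B$ is holomorphic, $\varepsilon>0$, and the set $\{|\rho\circ\varphi|\leq\varepsilon\}$ covers at least half of the area of $\Delta_t$ for every $t\in(0,1)$, then
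\[
|\varphi'(0)|\leq C\varepsilon^{\alpha}.
\]
\end{lemma}

\begin{proof}
By results of D'Angelo (\cite{DA}, see also \cite[Theorems~6.5 and 6.6]{DK}), the type of a real-analytic hypersurface without complex curves is locally bounded. Hence there is $m$ such that $\rho$ vanishes to order at most $m$ along any non-singular holomorphic curve, at any point of $\overline B$. For $z\in\overline B$ and $a=(a_1,\dots,a_m)\in(\C^n)^m$, let $T_{z,a}$ be the Taylor polynomial of degree $m$ at $0$, in $\zeta$ and $\overline\zeta$, of $\rho(z+\sum a_k\zeta^k)$. Let $\|T_{z,a}\|$ be the Euclidean norm of its coefficients. If $T_{z,a}=0$, then $a_1=0$. The \L ojasiewicz inequality \cite[Theorem~6.4]{BM} therefore gives $\ell\geq1$ such that
\begin{equation}\label{eq-loj}
|a_1|^{\ell}\leq C\|T_{z,a}\|\qquad\text{for } z\in\overline B,\ |a_k|\leq\operatorname{diam}B.
\end{equation}

By the Cauchy estimates we may assume $\varepsilon<1$. Let $T$ be the Taylor polynomial of degree $m$ of $\rho\circ\varphi$. Then $T=T_{z,a}$, where $z=\varphi(0)$ and the $a_k$ are the Taylor coefficients of $\varphi$, and $|\rho\circ\varphi-T|\leq C|\zeta|^{m+1}$ on $\Delta_{1/2}$. Put $t=\frac12\varepsilon^{1/(m+1)}$. Then $|T|\leq Ct^{m+1}$ on half of the area of $\Delta_t$. By the Remez inequality \cite{BG}, the norm of a polynomial of degree at most $m$ is bounded by a constant times its supremum on any subset of $\Delta$ of area at least $\pi/2$. Applied to $T(t\zeta)$, this gives $t^m\|T\|\leq Ct^{m+1}$. We conclude by \eqref{eq-loj}.
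\end{proof}

Note that, by the Cauchy estimates, the lemma remains true if $\alpha$ is decreased.

\medskip

Until the end of the proof of Theorem~\ref{thm-main} we work under its hypotheses, normalized as follows. We assume that $p=q=0$, that $\Omega\cap U=\{\rho<0\}$ and, after a dilation of the target, that $|f|\leq1$ on $\Omega\cap U$. Put $\Omega_t=\Omega\cap B_t$ and $\delta(x)=\operatorname{dist}(x,\partial\Omega)$, and let $\nu$ be the inner unit normal at $0$. We fix $r\in(0,1/8)$ so small that $\overline B_{8r}\subset U$ and
\begin{equation}\label{eq-cone}
x+s\nu\in\Omega,\quad \delta(x+s\nu)\geq s/2\qquad\text{for } x\in\Omega_{2r},\ 0\leq s\leq r.
\end{equation}
For $x\in\Omega_{4r}$ we have $\delta(x)\leq|x|$, $B(x,\delta(x))\subset\Omega\cap U$ and $|\rho(x)|\leq C\delta(x)$.

After a unitary change of coordinates in the target, and after shrinking $V$, we have $M'=\{\sigma=0\}$, where $\sigma(w)=2\Re w_n+O(|w|^2)$ is a real-analytic defining function. Write $Y=(Y',Y_n)\in\C^{n-1}\times\C$. The Levi form of $2\sigma^2-|w|^2$ at $0$ is $3|Y_n|^2-|Y'|^2$. So we can fix $r'\in(0,1)$ such that $\overline B_{2r'}\subset V$, $\sigma$ is $3$-Lipschitz on $\overline B_{2r'}$, and
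\begin{equation}\label{eq-levi}
\sum_{k,l}\frac{\partial^2(2\sigma^2-|w|^2)}{\partial w_k\partial\overline w_l}\,Y_k\overline Y_l\geq-2|Y'|^2\qquad\text{for } |w|\leq r',\ Y\in\C^n.
\end{equation}
By \eqref{eq-cluster} and compactness,
\begin{equation}\label{eq-unif}
\sigma(f(x))\to0\ \text{ as }\delta(x)\to0,\ \text{ uniformly for } x\in\Omega,\ |x|\leq r,\ |f(x)|\leq r'.
\end{equation}
Finally, we fix $\alpha$ for which Lemma~\ref{lem-disc} holds both for $\rho$ on $\overline B_{2r}$ and for $\sigma$ on $\overline B_{r'}$.

\medskip

Since $\Omega$ need not be pseudoconvex, $-\log\delta$ need not be plurisubharmonic. We replace $\delta$ by a radius of convergence of $f$. For $x\in\Omega_{4r}$ define $d(x)$ by
\[
\frac1{d(x)}=\max\Big\{1,\ \sup_{k\geq1}\Big(\frac{\|D^kf(x)\|}{k!}\Big)^{1/k}\Big\},
\]
where $\|\cdot\|$ is the norm of multilinear maps. This is a version of Smale's $\gamma$-invariant \cite{Sm}, and the proof of (2) below is the usual one for that invariant.

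\begin{lemma}\label{lem-d}
The function $d$ has the following properties.
\begin{enumerate}
\item $\delta/3\leq d\leq1$ and $\|Df\|\leq1/d$ on $\Omega_{4r}$.
\item $|d(x)-d(y)|\leq2|x-y|$ if the segment $[x,y]$ lies in $\Omega_{4r}$, and $-\log d$ is plurisubharmonic on $\Omega_{4r}$.
\item If $x\in\Omega_{2r}$ and $0<s\leq r$, then
\[
\tfrac1{30}(d(x)+s)\leq d(x+s\nu)\leq2(d(x)+s).
\]
\item If $x\in\Omega_{2r}$, $|f(x)|\leq r'$ and $|\sigma(f(x))|\geq d(x)$, then $\delta(x)\geq r'd(x)^2/6$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Cauchy estimates give $\|D^kf(x)\|\leq(k/\delta(x))^k$, and $k^k\leq e^kk!$.

(2) Let $|h|<\min\{d(x),\delta(x)\}$, $x+h\in\Omega_{4r}$ and $u=|h|/d(x)$. Differentiating the Taylor series at $x$, we get for $j\geq1$
\[
\frac{\|D^jf(x+h)\|}{j!}\leq\sum_{k\geq j}\binom kj\frac{|h|^{k-j}}{d(x)^k}=\frac1{d(x)^j(1-u)^{j+1}}.
\]
Hence $d(x+h)\geq d(x)(1-u)^2\geq d(x)-2|h|$. By (1), the two points can be exchanged when $h$ is small, so $d$ is locally $2$-Lipschitz. Thus $-\log d$ is continuous. Being a supremum of plurisubharmonic functions, it is plurisubharmonic.

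(3) The upper bound follows from (2). By (1), (2) and \eqref{eq-cone}, we have $d(x+s\nu)\geq\max\{s/6,\,d(x)-2s\}$. Use the first term if $d(x)\leq4s$ and the second otherwise.

(4) We may assume $\delta(x)\leq r'd(x)/2$. Let $x^*\in\partial\Omega$ be a point nearest to $x$. The Taylor series of $f$ at $x$ converges on $B(x,d(x))$, and its sum $w^*$ at $x^*$ satisfies
\[
|w^*-f(x)|\leq\sum_{k\geq1}\Big(\frac{\delta(x)}{d(x)}\Big)^k\leq\frac{2\delta(x)}{d(x)}\leq r'.
\]
Thus $w^*\in V$. Since $w^*$ is the limit of $f$ along $[x,x^*)$, \eqref{eq-cluster} gives $\sigma(w^*)=0$. Hence $d(x)\leq|\sigma(f(x))|\leq6\delta(x)/d(x)$.
\end{proof}

We now introduce the foliations. For $j\in\{0,\dots,n-1\}$ let
\[
F_j(z)=\big(f_1(z)+jz_1,\dots,f_{n-1}(z)+jz_{n-1},\,z_n\big),\qquad J_j=\det DF_j,
\]
and let $G_j=\{z\in\Omega_{2r}:J_j(z)\neq0\}$. For $x\in G_j$, let $R_j(x)$ be the supremum of the radii $R>0$ for which there is a holomorphic map $\varphi:\Delta_R\to G_j$ with
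\begin{equation}\label{eq-leaf}
\varphi(0)=x,\qquad F_j(\varphi(\zeta))=F_j(x)+(0,\dots,0,\zeta).
\end{equation}
Since $F_j$ is locally biholomorphic on $G_j$, such maps exist for small $R$ and are unique. So there is one defined on all of $\Delta_{R_j(x)}$, which we call the {\sl $j$-th leaf through $x$}. Its last component is $x_n+\zeta$, whence $R_j\leq2r<1/4$.

\begin{lemma}\label{lem-leaf}
With this notation:
\begin{enumerate}
\item for every $x\in\Omega_{2r}$ there is $j$ such that $|J_j(x)|\geq1/2$,
\item $R_j$ is lower semicontinuous on $G_j$,
\item $R_j(x)\geq c\,|J_j(x)|^2\delta(x)^{2n}$ for $x\in G_j$ with $|x|\leq r$,
\item if $\varphi$ is the $j$-th leaf through $x$, there is $b\in\C$ with $|b|=R_j(x)$ such that $R_j(\varphi(\zeta))\leq|\zeta-b|$ whenever $|\zeta|<R_j(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For fixed $x$, $J_j(x)$ is a monic polynomial of degree $n-1$ in $j$. Its finite difference of order $n-1$ equals $(n-1)!$, so $\max_j|J_j(x)|\geq(n-1)!/2^{n-1}\geq1/2$.

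(2) Let $\varphi$ be the $j$-th leaf through $x$ and let $R<R_j(x)$. The map $F_j$ is injective on the compact set $\varphi(\overline\Delta_R)$ and locally biholomorphic, hence biholomorphic on a neighborhood of this set in $G_j$. Its inverse provides solutions of \eqref{eq-leaf} on $\Delta_R$ for all points near $x$.

(3) Write $\delta=\delta(x)$. The ball $B(x,\delta/2)$ lies in $\Omega_{2r}$, and on it $\|DF_j\|\leq C/\delta$ and $\|D^2F_j\|\leq C/\delta^2$. Let $\mu$ be the least singular value of $DF_j(x)$. Then $c|J_j(x)|\delta^{n-1}\leq\mu\leq1$, the upper bound coming from the last row. For $t=c\mu\delta^2$ with $c$ small, we have $t\leq\delta/2$ and $\|DF_j-DF_j(x)\|\leq\mu/2$ on $B(x,t)$. So $F_j$ maps $B(x,t)$ biholomorphically onto a set containing $B(F_j(x),\mu t/2)$, and $R_j(x)\geq\mu t/2$.

(4) Put $R=R_j(x)$. Suppose that $\varphi$ extends holomorphically, with values in $G_j$, to a disc around each point of $\partial\Delta_R$. These extensions glue to a solution of \eqref{eq-leaf} on a larger disc, which is impossible. So there is $b\in\partial\Delta_R$ at which no such extension exists. If $R_j(\varphi(\zeta))>|\zeta-b|$, then the $j$-th leaf through $\varphi(\zeta)$, with its variable translated by $\zeta$, is such an extension.
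\end{proof}

\section{Proof of the main results}\label{S3}

\subsection{The distance estimate}

The core of the proof is the following estimate.

\begin{proposition}\label{prop-dist}
There exist $C>0$ and $\kappa\in(0,1]$ such that
\[
\sigma(f(z))^2\leq C\,d(z)^{\kappa}
\]
for all $z\in\Omega$ with $|z|\leq r/2$ and $|f(z)|\leq r'/2$.
\end{proposition}

\begin{proof}
We show that an auxiliary function of a point $x$, a scale $s$ and an index $j$ cannot have a positive maximum. The use of the translates $x+s\nu$ with weights $s^\kappa$ is modeled on the construction of H\"older plurisubharmonic exhaustions in \cite{H}.

\medskip
\noindent{\bf Step 1. The auxiliary function.} Put
\[
N=4n+3,\qquad A=2n+6,\qquad \kappa=\min\Big\{\alpha,\frac1{3(A+3)}\Big\},
\]
\[
\lambda_1=e^{-3(A+3)},\qquad\lambda_2=\big(2(A+3)\big)^{1/\kappa}.
\]
Note that $\lambda_1^\kappa\geq1/e$. Let $0<d_0\leq r/\lambda_2$. We call a triple $(x,s,j)$, with $x\in\Omega$, {\sl admissible} if
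\begin{equation}\label{eq-adm}
\begin{gathered}
|x|\leq r,\qquad|f(x)|\leq r',\qquad d(x)\leq d_0,\qquad d(x)\leq|\sigma(f(x))|,\\
\lambda_1d(x)\leq s\leq\lambda_2d(x),\qquad|J_j(x)|\geq s.
\end{gathered}
\end{equation}
For such a triple, $s\leq\lambda_2d_0\leq r<1/8$. Lemma~\ref{lem-d} gives $\delta(x)\leq3d_0$, $|J_j(x)|\leq Cs^{1-n}$ and $\delta(x)\geq cs^2$. Hence $R_j(x)\geq cs^{4n+2}$ by Lemma~\ref{lem-leaf}(3). These constants do not depend on $d_0$. Using also \eqref{eq-unif}, we fix $d_0$ so small that every admissible triple satisfies
\begin{equation}\label{eq-d0}
|J_j(x)|\leq s^{-n},\qquad R_j(x)\geq s^N,\qquad2\sigma(f(x))^2\leq\tfrac14\min\{r,r'\}^2.
\end{equation}

On admissible triples define
\[
P(x,s,j)=A+\log\frac{d(x+s\nu)}s-\Big(\frac{\log R_j(x)}{N\log s}\Big)^2+\frac{2\log|J_j(x)|}{\log s}.
\]
By \eqref{eq-d0}, the square lies in $[0,1]$ and the last term is at least $-2n$. Since $\log30<4$, Lemma~\ref{lem-d}(3) gives
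\begin{equation}\label{eq-Plow}
P(x,s,j)\geq1+\log\big(1+d(x)/s\big).
\end{equation}
For each $x$, choose $j(x)$ with $|J_{j(x)}(x)|\geq1/2$, by Lemma~\ref{lem-leaf}(1). For $j=j(x)$ the last term of $P$ is less than $1$, because $s<1/4$. If $x$ satisfies the first line of \eqref{eq-adm}, then $(x,d(x),j(x))$ is admissible, and by Lemma~\ref{lem-d}(3)
\begin{equation}\label{eq-Pup}
P(x,d(x),j(x))\leq A+\log4+1\leq A+3.
\end{equation}

Now fix $z$ as in the statement. For $\Lambda\geq2e\,d_0^{-\kappa}$, set
\[
\Theta(x,s,j)=2\sigma(f(x))^2-|f(x)-f(z)|^2-|x-z|^2-\Lambda s^\kappa P(x,s,j).
\]

\medskip
{\sl Claim.} There is $\Lambda$, independent of $z$, such that $\Theta\leq0$ on all admissible triples.
\medskip

The Claim implies the proposition. Indeed, the estimate is trivial if $d(z)>d_0$ or $d(z)>|\sigma(f(z))|$. Otherwise $(z,d(z),j(z))$ is admissible, and \eqref{eq-Pup} gives $2\sigma(f(z))^2\leq\Lambda(A+3)d(z)^\kappa$.

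To prove the Claim, we assume that $\Theta$ takes a positive value $\theta$, and we bound $\Lambda$ by a constant independent of $z$.

\medskip
\noindent{\bf Step 2. The maximum is attained, and no constraint is active there.} On the set $\{\Theta\geq\theta\}$ we have $2\sigma(f(x))^2\geq\theta$. By \eqref{eq-unif}, this inequality bounds $\delta(x)$ from below, hence also $d(x)$, $s$ and $|J_j(x)|$. So the admissible triples satisfying it form a compact set. By Lemma~\ref{lem-leaf}(2), $\Theta$ is upper semicontinuous. It therefore attains its maximum at an admissible triple $(x,s,j)$, which we fix from now on. Let us check that all the inequalities \eqref{eq-adm} are strict at this triple.

Since $\Theta>0$, $P\geq1$ and $s^\kappa\geq d(x)^\kappa/e$, we get from \eqref{eq-d0}
\[
|f(x)-f(z)|^2+|x-z|^2+\frac\Lambda e\,d(x)^\kappa<2\sigma(f(x))^2\leq\tfrac14\min\{r,r'\}^2.
\]
Hence $|x|<r$ and $|f(x)|<r'$. By the lower bound on $\Lambda$, we also have $d(x)<d_0$ and $d(x)^2\leq d(x)^\kappa<\sigma(f(x))^2$.

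If $s=\lambda_1d(x)$, then \eqref{eq-Plow} gives $s^\kappa P\geq\frac3e(A+3)d(x)^\kappa$. If $s=\lambda_2d(x)$, it gives $s^\kappa P\geq2(A+3)d(x)^\kappa$. In both cases, by \eqref{eq-Pup}, $\Theta$ would be strictly larger at $(x,d(x),j(x))$.

If $|J_j(x)|=s$, then the last two terms of $P(x,s,j)$ add up to at least $1$. For the admissible triple $(x,s,j(x))$ they add up to less than $1$, so $\Theta$ would again be strictly larger there.

Consequently, $(y,s,j)$ is admissible for all $y$ close to $x$.

\medskip
\noindent{\bf Step 3. The leaf through $x$ is large.} Let $R=R_j(x)$, let $\varphi:\Delta_R\to G_j$ be the $j$-th leaf through $x$, and let $b$ be given by Lemma~\ref{lem-leaf}(4). For $\zeta$ near $0$ put
\begin{align*}
u(\zeta)&=2\sigma(f(\varphi(\zeta)))^2-|f(\varphi(\zeta))-f(z)|^2-|\varphi(\zeta)-z|^2
+\Lambda s^\kappa\Big(\frac{\log|\zeta-b|}{N\log s}\Big)^2,\\
v(\zeta)&=-\Lambda s^\kappa\Big(A+\log\frac{d(\varphi(\zeta)+s\nu)}s+\frac{2\log|J_j(\varphi(\zeta))|}{\log s}\Big).
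\end{align*}
For small $\zeta$ we have $R_j(\varphi(\zeta))\leq|\zeta-b|<1$, and the first inequality is an equality at $0$. Hence $u(\zeta)+v(\zeta)\leq\Theta(\varphi(\zeta),s,j)$, with equality at $0$, and so $u+v$ has a local maximum at $0$. The function $u$ is smooth. The function $v$ is subharmonic, by Lemma~\ref{lem-d}(2) and because $J_j\circ\varphi$ has no zeros. Taking means over small circles, we obtain $u_{\zeta\overline\zeta}(0)\leq0$.

Let $Y=(f\circ\varphi)'(0)$. Differentiating \eqref{eq-leaf} gives $Y_k=-j\varphi_k'(0)$ for $k<n$, so $|Y'|\leq n|\varphi'(0)|$. Moreover,
\[
\frac{\partial^2}{\partial\zeta\partial\overline\zeta}\big(\log|\zeta-b|\big)^2=\frac1{2|\zeta-b|^2}.
\]
Together with \eqref{eq-levi}, this yields
\[
0\geq u_{\zeta\overline\zeta}(0)\geq-(2n^2+1)|\varphi'(0)|^2+\frac{\Lambda s^\kappa}{2N^2(\log s)^2R^2},
\]
that is,
\begin{equation}\label{eq-large}
\Lambda s^\kappa\leq2N^2(2n^2+1)(\log s)^2\big(R|\varphi'(0)|\big)^2.
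\end{equation}

\medskip
\noindent{\bf Step 4. The leaf through $x$ is small.} The function
\[
h(\zeta)=\log\frac{30\,d(\varphi(\zeta)+s\nu)}s
\]
is superharmonic on the whole disc $\Delta_R$. By Lemma~\ref{lem-d}(3) and \eqref{eq-adm},
\[
h\geq\log\big(1+(d\circ\varphi)/s\big)\geq0,\qquad h(0)\leq H:=\log\big(60(1+1/\lambda_1)\big).
\]
For every $t<R$, the mean of $h$ over $\Delta_t$ is at most $H$. So $h\leq2H$ on at least half of the area of $\Delta_t$. At these points $d\circ\varphi\leq e^{2H}s$, and therefore $|\rho\circ\varphi|\leq Cs$ by Lemma~\ref{lem-d}(1). Applying Lemma~\ref{lem-disc} to $\zeta\mapsto\varphi(R\zeta)$, we find
\[
R|\varphi'(0)|\leq Cs^\alpha.
\]
Since $\kappa\leq\alpha$, \eqref{eq-large} now gives $\Lambda\leq Cs^{\alpha}(\log s)^2\leq C'$, where $C'$ depends neither on $\Lambda$ nor on $z$. The Claim thus holds for every sufficiently large $\Lambda$.
\end{proof}

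\subsection{Proof of Theorem~\ref{thm-holder}}

We first turn Proposition~\ref{prop-dist} into a bound on the differential, by applying Lemma~\ref{lem-disc} in the target as in \cite[Section~4]{E}.

\begin{lemma}\label{lem-grad}
Let $\beta=\alpha\kappa/4$. There is $C>0$ such that $\|Df(z)\|\leq C\delta(z)^{\beta-1}$ for all $z\in\Omega$ with $|z|\leq r/4$ and $|f(z)|\leq r'/4$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(z)$. If $d(z)\geq\delta^{1/2}$, then $\|Df(z)\|\leq\delta^{-1/2}\leq\delta^{\beta-1}$.

Assume $d(z)<\delta^{1/2}$, and put $t=r'\delta/8$. For $y\in B(z,t)$, the Schwarz lemma gives $|f(y)-f(z)|\leq2t/\delta=r'/4$. Thus $|y|\leq r/2$ and $|f(y)|\leq r'/2$, while $d(y)\leq2\delta^{1/2}$ by Lemma~\ref{lem-d}(2). By Proposition~\ref{prop-dist}, $|\sigma\circ f|\leq C\delta^{\kappa/4}$ on $B(z,t)$. For a unit vector $X$, we apply Lemma~\ref{lem-disc} to $\sigma$ and to the disc $\zeta\mapsto f(z+t\zeta X)$. This gives $t|Df(z)X|\leq C\delta^\beta$.
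\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-holder}]
We show that $|f|\leq r'/4$ near $0$. Let $z\in\Omega$, $|z|\leq r/8$ and $0<t\leq r/8$. By \eqref{eq-cone} and Lemma~\ref{lem-grad},
\[
\Big|\frac{\partial}{\partial t}f(z+t\nu)\Big|\leq Ct^{\beta-1}\qquad\text{whenever } |f(z+t\nu)|\leq r'/4.
\]
Choose $t_0\in(0,r/8]$ such that the integral of the right-hand side over $(0,t_0)$ is at most $r'/16$. By continuity in $t$, for every $t_1\in[0,t_0]$ we have
\begin{equation}\label{eq-trap}
|f(z+t_1\nu)|\leq\frac{r'}8\quad\Longrightarrow\quad\sup_{0\leq t\leq t_0}|f(z+t\nu)-f(z+t_1\nu)|\leq\frac{r'}{16}.
\end{equation}

Since $0\in\cl_f(0)$, there are $z_k\in\Omega$ with $z_k\to0$ and $f(z_k)\to0$. By \eqref{eq-cone}, $t_0\nu\in\Omega$. Applying \eqref{eq-trap} to $z_k$ with $t_1=0$ and letting $k\to\infty$, we get $|f(t_0\nu)|\leq r'/16$. Hence $|f(z+t_0\nu)|\leq r'/8$ for all $z\in\Omega$ close to $0$. For these $z$, \eqref{eq-trap} with $t_1=t_0$ gives $|f(z)|<r'/4$.

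Thus $\|Df\|\leq C\delta^{\beta-1}$ on $\Omega_\varepsilon$ for some $\varepsilon>0$. Let $x,y\in\Omega$ be close to $0$ and put $t=4|x-y|$. By \eqref{eq-cone}, the segment $[x+t\nu,y+t\nu]$ lies in $\Omega$, and $\delta\geq t/4$ on it. Integrating $Df$ along the polygonal path with vertices $x$, $x+t\nu$, $y+t\nu$, $y$, we obtain $|f(x)-f(y)|\leq C|x-y|^\beta$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm-holder} uses only that the two hypersurfaces are of class $C^2$ and satisfy the conclusion of Lemma~\ref{lem-disc}.
\end{remark}

\subsection{Proofs of Theorem~\ref{thm-main} and Corollaries~\ref{cor-schwarz} and \ref{cor-proper}}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Theorem~\ref{thm-holder}, $f$ extends continuously to $\overline\Omega\cap W$ for some open neighborhood $W\subset U$ of $p$, and $f(p)=q$. Shrinking $W$, we may assume that $f(\overline\Omega\cap W)\subset V$. By \eqref{eq-cluster}, the boundary values of $f$ define a continuous CR map from $\partial\Omega\cap W$ to $M'$. By Theorem~\ref{thm-DP}, this map has a holomorphic extension $\widehat f$ near $p$. Since $f-\widehat f$ vanishes on $\partial\Omega$ near $p$, the boundary uniqueness theorem shows that $f=\widehat f$ on $\Omega$ near $p$.
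\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-schwarz}]
Let $p\in M$. As $f$ is bounded, $\cl_f(p)$ contains a point $q$. Apply Theorem~\ref{thm-main}, with $U$ such that $\partial\Omega\cap U\subset M$ and with $V$ an open set in which $M'$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-proper}]
By assumption, $\cl_f(\partial D\cap U)\subset\overline{D'}\setminus D'=\partial D'$. Hence \eqref{eq-cluster} holds with $M'=\partial D'\cap V$, for a small neighborhood $V$ of $q$.
\end{proof}

\section{Examples}\label{S4}

We first show that finite type cannot be omitted on either side.

\begin{example}
Let $\Omega=B_1$ and $f(z)=((1-z_1)^i,0,\dots,0)$. This map is bounded, and its cluster values lie in the hyperplane $\{\Re w_n=0\}$. It has no limit at $(1,0,\dots,0)$.

Next, let $\Omega=\{\Re z_1>0\}\cap B_1$ and $f(z)=(z_1^{1/4},0,\dots,0,\sqrt2\,z_1^{1/2})$. This map sends $\{\Re z_1=0\}$ into the strongly pseudoconvex hypersurface $\{\Re w_n=|w'|^2\}$. It does not extend holomorphically to $0$.
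\end{example}

\begin{remark}
Cluster values cannot be replaced by radial limits almost everywhere (cf.\ \cite{SV12}). If $g$ is a non-constant inner function on $B_1$ \cite{Al}, then $(g,0,\dots,0)$ has radial limits in the unit sphere almost everywhere. It extends across no boundary point, since otherwise $|g|=1$ on an open piece of the sphere and $g$ would be constant.

Moreover, the target cannot have larger dimension than the source. There are proper holomorphic maps from the ball of $\C^n$ to the ball of $\C^{n+1}$ which do not extend holomorphically across the boundary \cite{Do}.
\end{remark}

The last example shows that Theorem~\ref{thm-main} applies at points where neither Hartogs extension nor plurisubharmonic peak functions are available.

\begin{example}\label{ex-peak}
Let $\chi(z_1,z_2,z_3)=\Re z_3+|z_1|^2+|z_1|^4-|z_2|^2$ and
\[
\Omega=\{z\in\C^4:\Re z_4+\chi(z_1,z_2,z_3)^2<0\}.
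\]
The function $1/z_4$ is holomorphic on $\Omega$ and does not extend to $0$.

Let $\varphi$ be a germ of a holomorphic curve in $\partial\Omega$ with $\varphi(0)=0$. The harmonic function $\Re\varphi_4$ has a maximum at $0$, so $\varphi_4=0$ and $\chi(\varphi_1,\varphi_2,\varphi_3)=0$. The purely holomorphic terms in this identity give $\varphi_3=0$. If $\varphi_1\not\equiv0$, then $\log(1+|\varphi_1|^2)=\log|\varphi_2/\varphi_1|^2$ is harmonic on a punctured neighborhood of $0$, which is impossible. So $\varphi$ is constant. Since finite type is an open condition \cite{DA}, $\Omega$ is real-analytic of finite type at $0$.

Suppose that $u$ is continuous on $\overline\Omega$ near $0$, plurisubharmonic inside, and has a strict maximum at $0$. Let $S=\{\chi=0\}\subset\C^3$, so that $S\times\{-s\}\subset\Omega$ for $s>0$. For small $s,\eta>0$, a regularization of $u(\cdot,-s)+\eta|\cdot|^2$ is a smooth strictly plurisubharmonic function whose restriction to $S$ has a local maximum at a point close to $0$. On the complex tangent space of $S$ at that point, its Levi form is then bounded above by a real multiple of the Levi form of $\chi$. This is impossible, because the latter has eigenvalues of both signs there. Hence $\Omega$ has no local plurisubharmonic peak function at $0$.
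\end{example}

\end{document}
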